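\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,centering,text={6.5in,9in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}

\begin{document}

\title[Capacities recognize generic convex domains]{Symplectic capacities recognize generic convex domains in $\RR^4$}
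\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that symplectic capacities are a complete invariant for the interiors of generic convex domains in $\RR^4$. More precisely, we describe a $C^\infty$-residual set of star-shaped domains in which any two dynamically convex members with the same capacities have symplectomorphic interiors. For these domains this gives positive answers to the recognition question of Cieliebak, Hofer, Latschev and Schlenk, and to Usher's question on the nondegeneracy of the symplectic Banach--Mazur distance. We also prove that every almost volume filling embedding between two such domains agrees, away from the boundary, with a symplectomorphism of their interiors.

The symplectomorphisms are built from the closed characteristics that carry the ECH capacities. Generically these fill the boundary evenly, and they sweep out symplectic annuli in the complement of any almost volume filling embedding. We classify these annuli by braids and then inflate along them.
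\end{abstract}

\maketitle

\section{Introduction}

Symplectic capacities, as axiomatized by Ekeland and Hofer in \cite{ekh}, are numerical invariants that are monotone under symplectic embeddings and scale like the symplectic form. Many are now known, including the sequences of Gutt and Hutchings \cite{gh} and, in dimension four, the ECH capacities of Hutchings \cite{hu1}. In \cite[\S3.6]{chls}, Cieliebak, Hofer, Latschev and Schlenk ask whether all capacities together determine a symplectic manifold.\footnote{Capacities are not required to be normalized. They include the generalized capacities of \cite{chls}, such as the one defined by the volume.} They observe that this is so among ellipsoids and among four-dimensional polydisks. Guggisberg and Ziltener \cite{gz} prove it for compact, simply connected, exact manifolds having a boundary component of negative helicity, a class that contains no star-shaped domain.

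For star-shaped domains with smooth boundary there are two negative results. Kerman and Liang \cite{kl} deform a toric domain in $\RR^4$ nontrivially while fixing its volume and its Gutt--Hutchings capacities. Eliashberg and Hofer \cite{elh} construct smooth convex domains that are not symplectomorphic although their interiors are. So one must use more capacities than those of \cite{gh}, and one can hope to recover only the interior. In this form the problem is posed by Usher \cite[\S1]{us}, who asks whether open star-shaped domains at symplectic Banach--Mazur distance zero are symplectomorphic. Here we solve it for generic convex domains in $\RR^4$.

\subsection{Results}
Equip $\RR^4=\CC^2$ with its standard form $\omega_0=d\lambda_0$, where $\lambda_0$ is the radial primitive. Let $(S,\xi)$ be the unit sphere with its standard contact structure. A \emph{star-shaped domain} $X$ is compact and has smooth boundary transverse to the rays from the origin. Radial projection turns $\lambda_0|_{\partial X}$ into a contact form $\lambda_X$ on $(S,\xi)$. We give the set $\cX$ of star-shaped domains the $C^\infty$-topology of these forms, and write $tX=\{\sqrt t\,x\mid x\in X\}$. The domain $X$ is \emph{dynamically convex} if every closed Reeb orbit has Conley--Zehnder index at least $3$. By \cite{hwz}, this holds on the open subset of $\cX$ formed by the convex domains with positively curved boundary.

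An \emph{orbit set} is a finite sum $\alpha=\sum m_i\gamma_i$ of simple closed Reeb orbits with positive integer coefficients. Integration with respect to time makes it a measure on $S$, whose total mass is its action $\cA(\alpha)$. Throughout, $c_k(X)$ denotes the $k$th ECH capacity. It is the action of some orbit set. Consider the following conditions.
\begin{itemize}
\item[(G1)] All closed Reeb orbits of $\lambda_X$ are nondegenerate.
\item[(G2)] The periods of the simple closed orbits are linearly independent over $\QQ$.
\end{itemize}
When they hold, exactly one orbit set $\alpha_k(X)$ has action $c_k(X)$. Borrowing a word from \cite{kl}, we call a simple orbit a \emph{rib} of $X$ if it appears in some $\alpha_k(X)$.
\begin{itemize}
\item[(G3)] The measure $\lambda_X\wedge d\lambda_X$ is a weak limit of positive linear combinations of ribs.
\end{itemize}
Let $\cG\subset\cX$ be the set defined by (G1)--(G3).

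\bigskip
\noindent{\bf Do the capacities of a convex domain determine its interior?}
\medskip

Fix a $C^0$-dense sequence $X_1,X_2,\dots$ in $\cX$, and consider the embedding capacities
\[
e_j(M)=\sup\{a\mid aX_j \text{ embeds symplectically in } \Int M\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
The set $\cG$ is residual in $\cX$. For dynamically convex $X,Y\in\cG$ the following are equivalent.
\begin{itemize}
\item[(a)] $e_j(X)=e_j(Y)$ for all $j$.
\item[(b)] Every symplectic capacity takes the same value on $X$ and $Y$.
\item[(c)] For every $r<1$ there are symplectic embeddings $rX\to\Int Y$ and $rY\to\Int X$.
\item[(d)] The interiors of $X$ and $Y$ are symplectomorphic.
\end{itemize}
\end{theorem}

Condition (c) says that the (logarithmic) coarse Banach--Mazur distance of \cite{us} vanishes. Thus the coarse distance, and with it the larger fine distance, is a genuine metric on the symplectomorphism classes of these interiors. Note that both domains are assumed to be generic and dynamically convex. We do not know whether either assumption can be dropped.

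\bigskip
\noindent{\bf What do almost optimal embeddings look like?}
\medskip

In dimension four, embeddings of concave toric domains into convex ones are unique up to isotopy \cite{cg}. On the other hand, Gutt and Usher \cite{gu} find convex domains with embeddings into dilates of themselves that are knotted, and so are not restrictions of symplectomorphisms of the target. For our domains such knotting is confined to a neighborhood of the boundary when the embedding almost fills the volume.

\begin{theorem}\label{unknot}
Let $X,Y\in\cG$ be dynamically convex and satisfy {\rm(c)}. For every $s<1$ there is an $r\in(s,1)$ such that each symplectic embedding $rX\to\Int Y$ agrees on $sX$ with a symplectomorphism $\Int X\to\Int Y$.
\end{theorem}

\bigskip
\noindent{\bf How much of the boundary do the capacities see?}
\medskip

The interior of a nondegenerate domain remembers the periods on its boundary \cite{cfhw}. The capacities also remember how a dense family of closed orbits is knotted and linked.

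\begin{theorem}\label{links}
Let $X,Y\in\cG$ be dynamically convex and have the same capacities. Then there is a period-preserving bijection between their ribs, and on each finite set of ribs it is induced by a contactomorphism of $(S,\xi)$.
\end{theorem}

\subsection{Methods and Ideas}
The embeddings in (c) are unrelated to one another and satisfy no estimates, so one cannot pass to a limit. Instead we stack their complements into an infinite telescope. If each consecutive pair of complements forms a trivial cobordism, then the two ways of grouping them in pairs identify the telescope with a dilate of $\Int X$ and with the same dilate of $\Int Y$. This is Mazur's swindle. The work lies in making the pairs trivial.

\medskip
\noindent{\bf Ribs survive in thin cobordisms.} Since $c_k(X)=c_k(Y)$, the ECH cobordism maps produce holomorphic curves of very small area. We show that these are disjoint embedded cylinders joining corresponding ribs. Low energy curves are used in a similar way in the braid stability theorems of Alves and Meiwes \cite{am} and Hutchings \cite{hu3}.

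\medskip
\noindent{\bf Inflation along ribs.} Condition (G3) is generic by a variant of Irie's equidistribution argument \cite{ir}, which follows \cite{mns}. It implies that linking with a suitably weighted set of ribs approximates action. This relation goes back to Arnold \cite{ar}, and is used for Reeb flows in \cite{bhs,cdhr}. We need a pointwise version of it. With that version, inflation along the cylinders, in the sense of Lalonde and McDuff \cite{lm}, nearly rescales both boundaries. As a result, a cobordism whose cylinders can be deformed to the trivial ones becomes trivial after adding short collars.

\medskip
\noindent{\bf Braids and coherence.} For dynamically convex domains the first rib binds an open book with disk pages \cite{hhr,hr}. Such disks were used by Edtmair \cite{ed} to construct sharp embeddings. Here they allow us to apply Gromov's pencil of lines, which shows that our cylinders are always the trace of a braid isotopy. These isotopies must then be chosen compatibly for larger and larger sets of ribs. The JSJ decomposition of link exteriors shows that this can be done.

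\subsection{Organization}
In Section \ref{generic} we prove that $\cG$ is residual. The cylinders are constructed in Section \ref{thin}, used for inflation in Section \ref{inflation}, and classified in Section \ref{braids}. Section \ref{proofs} assembles the telescope, and Section \ref{open} lists some remaining problems.

\section{Generic rib cages}\label{generic}

We write $c_k(\lambda_X)=c_k(X)$ and $\vol_\lambda=\lambda\wedge d\lambda$, and denote by $\langle g\rangle_\mu$ the mean of a function $g$ with respect to a measure $\mu$. Monotonicity gives $|\log c_k(e^f\lambda)-\log c_k(\lambda)|\le\|f\|_{C^0}$, and the Weyl law of \cite{chr} states that
\begin{equation}\label{weyl}
\lim_{k\to\infty}\frac{c_k(\lambda)^2}{2k}=\int_S\vol_\lambda .
\end{equation}

\begin{proposition}\label{residual}
The set $\cG$ is residual in $\cX$.
\end{proposition}

\begin{proof}
It is standard that (G1) and (G2) are residual conditions. For $g\in C^\infty(S)$ and $\eps>0$, let $O(g,\eps)$ be the set of $\lambda$ for which there is a $k\ge1$ such that \emph{every} orbit set $\alpha$ of action $c_k(\lambda)$ satisfies
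\[
\langle g\rangle_\alpha>\langle g\rangle_{\vol_\lambda}-\eps .
\]
If $\lambda_i\to\lambda$, then orbit sets of action $c_k(\lambda_i)$ subconverge, as measures, to an orbit set of action $c_k(\lambda)$. Hence $O(g,\eps)$ is open.

To see that it is dense, fix $\lambda$ and a small $\tau>0$, and put $\lambda_t=e^{f+tg}\lambda$ for $t\in[0,\tau]$. When $f=0$, equation \eqref{weyl} and Jensen's inequality give
\[
\lim_{k\to\infty}\log\frac{c_k(e^{f+\tau g}\lambda)}{c_k(e^f\lambda)}=\frac12\log\langle e^{2\tau g}\rangle_{\vol_\lambda}\ge\tau\langle g\rangle_{\vol_\lambda}.
\]
So for some $k$ and all small $f$ the logarithm on the left exceeds $\tau(\langle g\rangle_{\vol_\lambda}-\eps/2)$. Since $\log c_k(\lambda_t)$ is Lipschitz, and $\tau$ and $f$ are small,
\begin{equation}\label{slope}
\frac{d}{dt}\log c_k(\lambda_t)>\langle g\rangle_{\vol_{\lambda_t}}-\eps
\end{equation}
on a set of positive measure.

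As in \cite{ir}, for generic $f$ the form $\lambda_t$ is nondegenerate for almost every $t$. Indeed, the pairs consisting of a form and a simple closed orbit make up a manifold whose projection to the space of forms is Fredholm of index zero. The critical points of the projection are the orbits with eigenvalue $1$, and the other roots of unity occur along countably many hypersurfaces. For generic $f$ our path is transverse to the projection and to its restrictions to these hypersurfaces, and Sard's theorem applies.

The orbit sets at nondegenerate parameters lie on countably many smooth branches $\alpha_t$, and along each of them $\frac{d}{dt}\log\cA(\alpha_t)=\langle g\rangle_{\alpha_t}$. Two functions of $t$ can have equal values and different derivatives at only countably many points. Thus, for almost every $t$, the left side of \eqref{slope} equals $\langle g\rangle_\alpha$ for every orbit set $\alpha$ of action $c_k(\lambda_t)$. Some $\lambda_t$ therefore lies in $O(g,\eps)$, which proves density.

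Now suppose that $\lambda$ satisfies (G1) and (G2), and lies in $O(g,1/j)$ for all $j$ and all $g$ in a countable $C^0$-dense set. Then $\sup_k\langle g\rangle_{\alpha_k}\ge\langle g\rangle_{\vol_\lambda}$ for every continuous $g$. By the Hahn--Banach theorem, the normalized volume lies in the closed convex hull of the measures $\alpha_k/c_k$. This gives (G3).
\end{proof}

\section{Ribs and thin cobordisms}\label{thin}

\subsection{Marked cobordisms}
Let $U,V\in\cX$. A \emph{cobordism from $U$ to $V$} is a symplectic manifold $W$ diffeomorphic to $[0,1]\times S$, together with symplectic identifications of a collar of its lower boundary with an outer collar of $\partial U$, and of a collar of its upper boundary with an inner collar of $\partial V$. An embedding $\phi\colon U\to\Int V$ gives the cobordism $W_\phi=V\smallsetminus\Int\phi(U)$. We call $W$ \emph{trivial} if it is symplectomorphic to $V\smallsetminus\Int U$ by a map that is the identity near the boundary.

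Cobordisms can be rescaled and stacked. They can also be \emph{padded}, by attaching $U\smallsetminus\Int U'$ and $V'\smallsetminus\Int V$ for $U'\subset U$ and $V\subset V'$. If $W$ goes from $aX$ to $bY$, for given domains $X$ and $Y$, its \emph{length} is $\log(b/a)$, and $W^\eps$ denotes the padded cobordism from $e^{-\eps}aX$ to $e^{\eps}bY$.

A \emph{link} will be a finite set of disjoint labelled knots in $S$ that are positively transverse to $\xi$. The cone over a link is a symplectic surface in $\CC^2\smallsetminus\{0\}$. A \emph{marking} of $W$ from $K_-$ to $K_+$ is a disjoint union of embedded symplectic annuli which agrees in the lower and upper collars with the cones over $K_-$ and $K_+$, and joins knots with the same label. Two marked cobordisms are \emph{equivalent} if they belong to a smooth family in which $K_\pm$ are fixed, while $U$ and $V$ may vary. Let $\cC(K_-,K_+)$ be the set of classes. Rescaling, padding and stacking define a composition of classes, whose identities are the trivial cobordisms marked by cones. Deleting components respects composition.

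There are two evident sources of invertible classes. A contactomorphism lifts to a homogeneous symplectomorphism of $\CC^2\smallsetminus\{0\}$, and this can be used to change the upper collar of a trivial cobordism. An isotopy of links $p=(K_\sigma)$, constant for large $|\sigma|$, has a \emph{trace} $[p]$. It is represented by the surface $\{\sqrt t\,x\mid x\in K_{\delta\log t}\}$, which is symplectic for small $\delta$. The trace depends only on the homotopy class of $p$ and respects concatenation. If $W_\tau$ is a family of marked cobordisms whose links move along isotopies $p_\pm$, then
\begin{equation}\label{moving}
[W_1]\circ[p_-]=[p_+]\circ[W_0],
\end{equation}
because $[p_+|_{[\tau,1]}]\circ[W_\tau]\circ[p_-|_{[0,\tau]}]$ is independent of $\tau$.

\subsection{Existence of markings}

\begin{proposition}\label{mark}
Suppose that $X,Y\in\cG$ satisfy {\rm(c)}. Then there is a period-preserving bijection $\gamma\mapsto\gamma'$ from the ribs of $X$ to those of $Y$. For each finite set $L$ of ribs of $X$ there is an $r_L<1$ with the following property. If $r_L<r<1$ and $\eps>0$, and $\phi\colon rX\to\Int Y$ and $\psi\colon rY\to\Int X$ are symplectic embeddings, then $W_\phi^\eps$ has a marking from $L$ to $L'$, and $W_\psi^\eps$ has a marking from $L'$ to $L$.
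\end{proposition}

\begin{proof}
By (c) the two domains have the same ECH capacities $c_k$. Fix $N$ so that each rib in $L$ appears in $\alpha_k=\alpha_k(X)$ for some $k\le N$. Only finitely many numbers in $[0,2c_N]$ are actions of orbit sets of $X$ or $Y$, where we include the empty set. Take $r^2>1/2$ so close to $1$ that $(r^{-2}-1)c_N$ is smaller than all the gaps between these numbers.

Let $W_-=rW_\phi$, a cobordism from $r^2X$ to $rY$, and let $W_+=W_\psi$. Their union $W$ is an exact cobordism from $r^2X$ to $X$. Choose generic cylindrical almost complex structures for $\lambda_X$ and $\lambda_Y$, and compatible extensions $J_\pm$ to the completions of $W_\pm$. Gluing along a neck of length $T$ gives $J_T$ on the completion of $W$.

\medskip
\noindent{\bf Step 1: Cylinders in $W$.}
Let $k\le N$. By definition \cite{hu1}, $c_k$ is the least action needed to represent an ECH class that is sent to $[\emptyset]$ by $U^k$. The cobordism map preserves this property of a class. By \cite[Theorem 1.9]{ht}, it is induced by a chain map whose coefficients vanish unless the corresponding generators are joined by a broken $J_T$-holomorphic current. Hence there is a broken current from a generator of $\lambda_X$-action at most $c_k$ down to one of $\lambda_X$-action at least $c_k$. By Stokes' theorem, the choice of $r$ and (G2), every orbit set between its levels, and at its two ends, equals $\alpha_k$. So we have a $J_T$-holomorphic current from $\alpha_k$ to $\alpha_k$. For the same reasons, each of its somewhere injective irreducible components $u$ has the same orbit set $\alpha\le\alpha_k$ at its positive and negative ends.

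Fix trivializations of $\xi$ along the orbits. The relative Chern number and the relative self-intersection number of $u$ are each the difference of the values of one function on its positive and negative orbit sets, since $W$ is a shell in $\CC^2$. So they vanish, and the relative adjunction formula \cite[\S3.3]{hu2} reads
\begin{equation}\label{adj}
\chi(u)+\mathrm{wr}(u)=2\delta(u)\ge0 .
\end{equation}
Here $\mathrm{wr}$ is the asymptotic writhe and $\delta$ counts singularities. An orbit of multiplicity one in $\alpha$ contributes nothing to the writhe. An orbit of multiplicity $m>1$ is elliptic, because $\alpha_k$ is an ECH generator, and its rotation number $\vartheta$ is irrational. If the positive ends at this orbit have multiplicities $d_i$, then by \cite[\S5.1]{hu2} their total writhe is at most
\[
\sum_i(d_i-1)\lfloor d_i\vartheta\rfloor+\sum_{i\ne j}\max\{d_i\lfloor d_j\vartheta\rfloor,d_j\lfloor d_i\vartheta\rfloor\}<m(m-1)\vartheta .
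\]
Likewise the writhe of the negative ends exceeds $m(m-1)\vartheta$. Such an orbit therefore contributes negatively to $\mathrm{wr}(u)$. As $\chi(u)\le0$, equation \eqref{adj} forces $u$ to be a cylinder with simple ends. Thus each $\gamma\in L$ is joined to itself by a $J_T$-holomorphic cylinder.

\medskip
\noindent{\bf Step 2: Stretching the neck.}
As $T\to\infty$ these cylinders subconverge to a building of genus zero \cite{behwz}, whose total area is $(1-r^2)\cA(\gamma)$. This is less than the area of any plane, and less than the area of any nontrivial cylinder in a symplectization level. There are no closed components, and every component has a positive end. So the building consists of a $J_+$-cylinder $u_\gamma^+$ from $\gamma$ down to the $m$-fold cover of a simple orbit $\gamma'$ of $Y$, and a $J_-$-cylinder $u_\gamma^-$ from this cover down to $\gamma$. Our choice of $r$ gives $\cA(\gamma)=m\cA(\gamma')$.

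Applying this to all the orbits of $\alpha_k$ produces an orbit set of $Y$ of action $c_k$, so $\gamma'$ is a rib of $Y$. Exchanging the roles of $X$ and $Y$ shows that $\cA(\gamma')$ is an integer multiple of the period of a simple orbit of $X$. By (G2) it follows that $m=1$. So the ribs of $X$ and $Y$ have the same periods, and $\gamma\mapsto\gamma'$ is the resulting bijection.

\medskip
\noindent{\bf Step 3: Embeddedness.}
For distinct $\gamma_1,\gamma_2\in L$ we have
\[
u^+_{\gamma_1}\cdot u^+_{\gamma_2}=\lk(\gamma_1,\gamma_2)-\lk(\gamma_1',\gamma_2')=-\,u^-_{\gamma_1}\cdot u^-_{\gamma_2}.
\]
In terms of self-linking numbers, adjunction gives $2\delta(u^+_\gamma)=\slk(\gamma)-\slk(\gamma')=-2\delta(u^-_\gamma)$. Positivity of intersections now shows that in each of the two completions the cylinders are embedded and disjoint.

\medskip
\noindent{\bf Step 4: Straightening the ends.}
On a cylindrical end with coordinate $s$, the cylinders are symplectic for every form $d(f(s)\lambda)$ with $f,f'>0$. Choose $f$ so that the end, up to and including a far away unit interval $I$, fits into the padding of size $\eps$. We may do this with $f|_I$ equal to a translate of one fixed function, however far out $I$ lies. Over $I$ the cylinders are then as $C^1$-close to the trivial ones as we like. Cutting them off there gives the markings.
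\end{proof}

\section{Inflation along ribs}\label{inflation}

In this section we fix $X\in\cG$ and write $\lambda=\lambda_X$ and $\vol=\vol_\lambda$. The Reeb vector field $R$ satisfies $\iota_R\vol=d\lambda$. A global frame $E_1,E_2$ of $\xi$ gives tubular coordinates
\[
(t,p)\mapsto y_p(t)=\exp_{\gamma(t)}(p_1E_1+p_2E_2)
\]
near each simple closed orbit $\gamma$. In them $|\partial_t-R|\le C_0|p|$, with $C_0$ independent of $\gamma$. Let $p_\gamma$ be the projection to the $p$-plane. Let $\sigma_\rho$ be a nonnegative $2$-form on this plane with integral one, support in $\{|p|\le\rho\}$, and density at most $\rho^{-2}$.

\subsection{Replacing the contact form by a linking form}

\begin{lemma}\label{model}
For every $\eps>0$ there are a finite set $L_\eps(X)$ of ribs and real weights $m_\gamma>0$ on it with the following property. For each finite set of ribs $L\supset L_\eps(X)$ and all sufficiently small $\rho$, there is a $1$-form $\beta$ on $S$ such that:
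\begin{itemize}
\item[(i)] $d\beta=\sum m_\gamma\,p_\gamma^*\sigma_\rho$.
\item[(ii)] $\beta$ vanishes on $\xi$ at the points of $L$.
\item[(iii)] For $0\le s<1$ the form $\beta_s=(1-s)\lambda+s\beta$ is a positive contact form. There is an isotopy $\psi_s$, starting at the identity and fixing $L$ pointwise, with $\psi_s^*\beta_s=e^{h_s}\lambda$ and $|h_s|<\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite{dg,ku}, the linking number of two loops in $S\subset\RR^4$ is the double integral over them of an $SO(4)$-invariant kernel
\[
G(x,u;y,v)=k(x,y)\det(x,u,y-x,v-u),\qquad u\in T_xS,\ v\in T_yS,
\]
where $k$ is smooth off the diagonal and $k=O(|x-y|^{-3})$. For a smooth vector field $Z$ preserving $\vol$, the Biot--Savart integral
\[
\BS(Z)_x(u)=\int_S G(x,u;y,Z(y))\,\vol(y)
\]
is a smooth $1$-form. Its integral over a loop is the flux of $Z$ through a spanning surface, so $d\,\BS(Z)=\iota_Z\vol$. In particular $\BS(R)=\lambda+dF$ for some function $F$.

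Below, $C$ and $c$ denote positive constants depending only on $\lambda$. Fix a small $\delta>0$. Using (G3), choose a combination of ribs $\mu=\sum m_\gamma\gamma$ close to $\vol$, and define $Z$ by $\iota_Z\vol=\sum m_\gamma p_\gamma^*\sigma_\rho$. Then $Z$ is a nonnegative multiple of $\partial_t$ in each tube, and
\[
\BS(Z)_x(u)=\sum_\gamma m_\gamma\int\left(\int G(x,u;y_p(t),\dot y_p(t))\,dt\right)\sigma_\rho(p).
\]
We claim that if $\mu$ is close enough to $\vol$, and $\rho$ is then small enough,
\begin{equation}\label{bs}
|\BS(Z)_x(u)-\BS(R)_x(R)|\le C\delta\quad\text{whenever }|u-R(x)|\le C_0\rho .
\end{equation}

Use a cutoff function to split $G$ into a continuous part and a singular part supported where $|x-y|\le\delta$. The contributions of the continuous part to the two terms differ by at most $\delta$, uniformly in $x$. Since $G=O(|x-y|^{-2})$, the singular part contributes at most $C\delta$ to $\BS(R)$. It remains to bound its contribution to $\BS(Z)$.

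Intersect the ribs in $\mu$ with the closed ball of radius $3\delta$ about $x$, and call a resulting arc a \emph{pass} if it comes within $2\delta$ of $x$. For small $\rho$ only the parts of the tubes lying over passes contribute. A pass lasts for a time between $c\delta$ and $C\delta$. Since $\mu$ is close to $\vol$, every such ball has $\mu$-measure at most $C\delta^3$. Hence the weights of the passes add up to at most $C\delta^2$.

Consider the curve $y_p$ over one pass. Let $d=d(p)$ be its distance from $x$, and shift time so that this distance is attained at $t=0$. Then
\begin{align*}
|y_p(t)-x|&\ge c(d+|t|),\\
|\dot y_p(t)-u|&\le C(d+|t|+\rho),\\
|y_p(t)-x-tu|&\le C(d+t^2+\rho|t|).
\end{align*}
In the determinant we may replace $y-x$ by $y-x-tu$. This yields
\[
|G|\le C\left(1+\frac{d+\rho}{(d+|t|)^2}\right),\qquad\text{and so}\qquad\int|G|\,dt\le C\left(1+\frac{\rho}{d(p)}\right).
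\]
If $p_0$ minimizes $d$ on the disk $\{|p|\le\rho\}$, then $2d(p)\ge d(p)+d(p_0)\ge c|p-p_0|$. Therefore $\int\rho\,d(p)^{-1}\sigma_\rho\le C$. Each pass thus contributes at most $C$ times its weight, and \eqref{bs} follows.

The form $\beta=\BS(Z)-dF$ satisfies (i). Choose $\eps'\in(0,1)$ with $\eps'/(1-\eps')<\eps$. For small $\delta$ and $\rho$, inequality \eqref{bs} gives
\begin{equation}\label{close}
|\beta(u)-\lambda(u)|<\eps'\lambda(u)
\end{equation}
for $u=R$ on $S$, and for $u=\partial_t$ on the tubes of radius $\rho$. To obtain (ii), subtract near each $\gamma\in L$ the differential of
\[
\chi(p/\rho')\,\bigl(p_1\,\beta_{\gamma(t)}(E_1)+p_2\,\beta_{\gamma(t)}(E_2)\bigr),
\]
where $\chi$ is a bump function equal to $1$ near $0$. As $dp(R)=O(|p|)$, this changes $\beta(R)$ and $\beta(\partial_t)$ by $O(\rho')$. So \eqref{close} survives when $\rho'$ is small.

Finally, $d\beta_s=\iota_{Z_s}\vol$ with $Z_s=(1-s)R+sZ$, and \eqref{close} holds for $u=Z_s$. Hence $\beta_s\wedge d\beta_s=\beta_s(Z_s)\vol$ is positive, and the Reeb field of $\beta_s$ is $R_s=Z_s/\beta_s(Z_s)$. For the isotopy $\psi_s$ of Gray's theorem we have
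\[
|\partial_sh_s|=|(\beta-\lambda)(R_s)|\circ\psi_s\le\frac{\eps'}{1-\eps'}<\eps .
\]
By (ii), the vector field generating $\psi_s$ vanishes on $L$.
\end{proof}

\subsection{Shortening and trivializing}

\begin{proposition}\label{inflate}
Let $L\supset L_\eps(X)$ be a finite set of ribs.
\begin{itemize}
\item[(1)] Every class in $\cC(L,L)$ is represented by a marked cobordism between dilates of $X$ of length less than $3\eps$.
\item[(2)] If a marked cobordism $W$ between dilates of $X$ represents the identity of $\cC(L,L)$, then $W^\eps$ is trivial.
\end{itemize}
\end{proposition}

\begin{proof}
Let $(W,\omega)$ be a cobordism from $aX$ to $X$ with a marking $\Sigma=\bigcup\Sigma_\gamma$ from $L$ to $L$. By Stokes' theorem $a<1$. In the collars we use coordinates $(t,x)\in(0,\infty)\times S$ with $\omega=d(t\lambda)$.

The Seifert framings at the two ends of $\Sigma_\gamma$ extend over it, because $W\cong[0,1]\times S$. Since $p_\gamma$ defines the same framing at both ends, it extends from the collars to a submersion $P_\gamma$, defined near $\Sigma_\gamma$, with $P_\gamma^{-1}(0)=\Sigma_\gamma$. Take $\rho$ so small that the fibers over $\{|p|\le\rho\}$ are symplectic annuli, and take $\beta$ from Lemma \ref{model}. The closed form $\eta=\sum m_\gamma P_\gamma^*\sigma_\rho$ satisfies
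\[
\eta\wedge\eta=0,\qquad\omega\wedge\eta\ge0,\qquad\eta|_\Sigma=0 .
\]
So for every $\kappa\ge0$ the form $\omega+\kappa\eta$ is symplectic on $W$ and on $\Sigma$.

In the collars this form has the primitive $t\lambda+\kappa\beta$, which restricts on each level to the contact form $(t+\kappa)\beta_s$ with $s=\kappa/(t+\kappa)$. The Liouville flow of this primitive and the maps $\psi_s$ provide new collars. They make $(W,\omega+\kappa\eta)$ a cobordism from a domain containing $e^{-\eps}(a+\kappa)X$ to a domain contained in $e^\eps(1+\kappa)X$. In the old collars the symplectic normal bundle of $\Sigma$ is $\xi$, on which the primitive vanishes by (ii). So the Liouville flow is tangent to $\Sigma$, and $\Sigma$ is still a marking from $L$ to $L$. After padding we get a marked cobordism $W(\kappa)$ from $e^{-\eps}(a+\kappa)X$ to $e^{\eps}(1+\kappa)X$. It depends smoothly on $\kappa$, it equals $W^\eps$ when $\kappa=0$, and its length is
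\begin{equation}\label{length}
2\eps+\log\frac{1+\kappa}{a+\kappa}.
\end{equation}
Taking $\kappa$ large proves (1).

For (2), let $W_\tau$, $\tau\in[0,1]$, be a family of marked cobordisms from $W_0=W$ to $W_1=X\smallsetminus\Int aX$. After padding and rescaling we may assume that $W_\tau$ goes from $a_\tau X$ to $X$, with $a_0=a_1=a$. The weights do not depend on $\rho$, so the construction above can be applied to the whole family with one small $\rho$ and one $\beta$. Let $(\tau,\kappa)$ run along the three segments
\[
(0,0)\to(0,\kappa_0)\to(1,\kappa_0)\to(1,0).
\]
For large $\kappa_0$, formula \eqref{length} shows that the length of $W_\tau(\kappa)$ never exceeds its initial value. Rescaling and padding once more, we obtain a path of cobordisms from $e^{-\eps}aX$ to $e^\eps X$ which starts at $W^\eps$ and ends at the trivial one. This is a path of symplectic forms on $[0,1]\times S$ that is constant near the boundary. Since $H^2_c((0,1)\times S)=0$, Moser's argument shows that $W^\eps$ is trivial.
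\end{proof}

\section{Markings and braids}\label{braids}

Use coordinates $(z,w)$ on $\CC^2$ and let $A=S\cap\{z=0\}$. The functions $\theta=\arg z$ and $v=w/|z|$ identify $S\smallsetminus A$ with $S^1\times\CC$, and there $\xi=\ker(d\theta+\operatorname{Im}\bar v\,dv)$. A link is \emph{braided} if it has the form $A\cup B$, where $B$ is a closed braid, meaning that $d\theta>0$ along it.

\emph{Shrinking}, that is $v\mapsto\delta v$ with $\delta\le1$, takes braided links to braided links. For small $\delta$ it makes any compact family of closed braids transverse to $\xi$. So a homotopy class of paths of closed braids between two braided links has a well-defined trace: shrink, follow the shrunken path, and expand.

\subsection{Braiding the ribs}
Let $X\in\cG$ be dynamically convex. By \cite{hhr}, $c_1(X)$ is the period of an unknotted simple orbit with self-linking number $-1$. So $\alpha_1(X)$ is this single orbit, which we call the \emph{first rib}.

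\begin{lemma}\label{braiding}
There is a diffeomorphism $f$ of $S$ which takes the first rib to $A$, and takes every finite set of ribs containing it to a braided link. It is the result of an isotopy that keeps all ribs transverse to $\xi$, followed by a contactomorphism.
\end{lemma}

\begin{proof}
By \cite{hr} the first rib bounds a disk-like global surface of section. This disk can be taken to be $\partial$-strong; see \cite{fh,ed}. It is then a fiber of a circle-valued function $\Theta$ which is smooth, and satisfies $d\Theta(R)>0$, up to the boundary of the real blow-up of $S$ along the rib.

We first make $\Theta$ standard near the rib. The linearized flow has positive rotation number relative to the disk. So there are tubular coordinates, in the framing of the disk, whose polar angle $\vartheta$ satisfies $d\vartheta(R)\ge c>0$ near the rib. If $\rho$ is the polar radius, then $\Theta-\vartheta$ and $R(\log\rho)$ are bounded. Replacing $\Theta$ by $\vartheta+\chi(\log\rho)(\Theta-\vartheta)$, for a slowly varying cutoff $\chi$, therefore preserves $d\Theta(R)>0$. We now have a smooth open book with disk pages. An orientation-preserving diffeomorphism $D$ takes it to $(A,\theta)$. Put $\lambda'=D_*\lambda_X$ and $R'=D_*R$.

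Next we use Giroux's interpolation \cite{gi}. Let $g(|z|)$ be nondecreasing, equal to $|z|^2$ near $A$, and constant outside a small neighborhood of $A$. Consider the path of forms
\[
\lambda'+s\,g\,d\theta\quad(0\le s\le T),\qquad\text{followed by}\qquad(1-t)\lambda'+t\lambda_0+Tg\,d\theta\quad(0\le t\le1).
\]
For any convex combination $\nu$ of $\lambda'$ and $\lambda_0$, the form $g\,d\theta\wedge d\nu+\nu\wedge dg\wedge d\theta$ is everywhere positive. So for large $T$ the path consists of contact forms. They are also positive on $R'$, because $d\theta(R')>0$ off $A$ and $\lambda_0(R')>0$ near $A$. The last contact structure is carried to $\xi$ by a diffeomorphism $E$ that changes only $|z|$ and $|w|$. The map $f=E\circ D$ braids the ribs, and Gray's theorem for our path factors it as stated.
\end{proof}

In particular $f$ determines invertible classes in $\cC(L,f(L))$, and these are compatible with deleting components.

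\subsection{Every marking is a trace}

\begin{proposition}\label{pencil}
Every class in $\cC(A\cup B_-,A\cup B_+)$, for braided links in which the two copies of $A$ have the same label, is the trace of a path of closed braids. In particular it is invertible.
\end{proposition}

\begin{proof}
After shrinking $B_\pm$, we may assume that the tangent planes of their cones are graphs of small real-linear maps $\ell\colon\CC_z\to\CC_w$.

Fill a representing cobordism with $U$ and attach $\CC^2\smallsetminus V$. By Gromov's theorem \cite{gr}, \cite[\S9.4]{ms}, the result is symplectomorphic to $\CC^2$ by a map which is the identity near infinity. Composing with a compactly supported symplectomorphism, we make this map the identity near the origin too. The marking, extended by cones, now consists of a symplectic plane $F_0$ that agrees with $\{z=0\}$ near the origin and near infinity, and a union $\Sigma$ of cylinders disjoint from $F_0$.

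\medskip
\noindent{\bf Step 1: A pencil.}
The framing $\partial_z$ is the Seifert framing of $A$, so it extends over $F_0$. Hence, for small $r_0$, there is an embedding $\Psi_0\colon\{|z|\le r_0\}\times\CC\to\CC^2$ which is the identity for small and for large $|w|$, and which takes $\{z=0\}$ to $F_0$. We may assume that the planes $F_c=\Psi_0(\{z=c\})$ are symplectic, and that they meet $\Sigma$ only in its conical part near the origin. Choose $r_1$ so large that these planes and the nonconical part of $\Sigma$ lie in $\{|z|<r_1\}$. Let $\Sigma^*$ be the compact surface obtained by cutting off the two conical ends of $\Sigma$ at $|z|=r_0/2$ and $|z|=2r_1$.

There is an $\omega_0$-tame $J$, standard outside a compact set, for which $\Sigma^*$, the planes $F_c$, and the planes $\{z=c\}$ with $|c|\ge r_1$ are holomorphic. Indeed, two tangent planes are prescribed only at points where $\Sigma$ is conical and the other plane is vertical. There
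\[
J=\begin{pmatrix}i&0\\ \ell i-i\ell&i\end{pmatrix}
\]
preserves both, and is tame since $\ell$ is small. It extends as required, because the tame structures preserving a given symplectic plane form a contractible space.

Extend $J$ to $\CC P^2$, where it is tamed by a K\"ahler form equal to $\omega_0$ on a large ball. Let $q$ be the point at infinity on the $w$-axis. The $J$-lines through $q$ are the fibers of a smooth fibration of the blow-up at $q$; see \cite{gr,we}. Labelling them by their directions at $q$, we obtain a fibration $\pi\colon\CC^2\to\CC$ by $J$-holomorphic planes. All the planes prescribed above are fibers. So $\pi=z$ near the origin and on $\{|z|\ge r_1\}$. Elsewhere $\pi=z+O(1/|w|)$ in $C^1$ as $|w|\to\infty$. Cutting off this error far from $\Sigma$, we may assume that $\pi=z$ outside a compact set, while the fibers remain symplectic.

\medskip
\noindent{\bf Step 2: No branch points.}
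On each cylinder of $\Sigma$ the map $\pi$ is a proper map to $\CC\smallsetminus\{0\}$, and near the ends it is the covering $z$. By positivity of intersections it is a branched covering, whose local degree is at least two wherever the cylinder is tangent to a fiber. Both surfaces have Euler characteristic zero, so by the Riemann--Hurwitz formula there are no such points. Thus $\Sigma$ is positively transverse to the fibers.

\medskip
\noindent{\bf Step 3: Straightening.}
The group of compactly supported diffeomorphisms of the plane is contractible. So $\Psi_0^{-1}$ extends to a diffeomorphism $\Psi$ of $\CC^2$, compactly supported in $\CC^2\smallsetminus\{0\}$, with $z\circ\Psi=\pi$. Then $\Psi(F_0)=\{z=0\}$, and $z$ is an orientation-preserving covering map on $\Psi(\Sigma)$. The slices of $\Psi(\Sigma)$ by the levels of $|z|$ form a path $p$ of closed braids from $B_-$ to $B_+$.

Let $\omega_z$ be the pullback of the area form of the $z$-plane, and put
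\[
\omega_{\tau,T}=(1-\tau)\omega_0+\tau\Psi_*\omega_0+T\omega_z .
\]
All these forms are positive on the vertical planes. Hence $\omega_{\tau,T}$ is symplectic, and is positive on $\Psi(F_0\cup\Sigma)$, for $\tau=1$ and all $T\ge0$, and also for large $T$ and all $\tau\in[0,1]$. Let $(\tau,T)$ run from $(1,0)$ to $(1,T_0)$ and then to $(0,T_0)$, and push everything forward by $(z,w)\mapsto(\sqrt{1+T}\,z,w)$. The resulting forms equal $\omega_0$ near the origin and near infinity. So we have a family of marked cobordisms, starting at the given one, whose links move by shrinking.

In the last member the form is $\omega_0$, and the surface is swept out by the path $p$ shrunk by the factor $(1+T_0)^{-1/2}$. For large $T_0$ its tangent planes are nearly horizontal, and they remain so when the path is slowed down. So the last member is the trace of the shrunken path, and \eqref{moving} completes the proof.
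\end{proof}

\subsection{Adding more and more components}
An inverse sequence of sets $Q_1\leftarrow Q_2\leftarrow\cdots$ is \emph{Mittag-Leffler} if, for each $n$, the images of $Q_N$ in $Q_n$ are the same for all large $N$. In that case these stable images surject onto one another, so every element of a stable image extends to a compatible sequence.

\begin{proposition}\label{ML}
Let $K_1\subset K_2\subset\cdots$ and $K_1'\subset K_2'\subset\cdots$ be braided links with matching labels and at least three components. Suppose that every $\cC(K_n,K_n')$ is nonempty. Then these sets form a Mittag-Leffler sequence under deletion of components.
\end{proposition}

\begin{proof}
Let $\cD_n$ be the set of isotopy classes of diffeomorphisms of $S$ that are the identity near $A$ and take $K_n$ to $K_n'$, preserving labels and orientations.

\medskip
\noindent{\bf Step 1: Reduction to mapping class groups.}
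Use a base point near $A$. The kernel of $\lk(\,\cdot\,,A)$ on $\pi_1(S\smallsetminus K_n)$ is the free fundamental group of the punctured page. An element of $\cD_n$ induces an isomorphism of these free groups. This isomorphism takes loops around punctures to loops around punctures, fixes the boundary loop, and intertwines the monodromies. By Artin's theorem \cite[\S1.4]{bi} it comes from a unique braid, which conjugates one monodromy to the other. As configuration spaces of the plane are aspherical, this braid determines a homotopy class of paths of closed braids.

Taking the trace defines a map $\cD_n\to\cC(K_n,K_n')$. It commutes with deletion, which amounts to killing meridians. It is onto by Proposition \ref{pencil}, since a path of closed braids extends to a page-preserving isotopy. It therefore suffices to treat the sets $\cD_n$. Let $G_n$ be the group defined like $\cD_n$ with $K_n'=K_n$. It acts simply transitively on $\cD_n$, so it suffices to prove that the sequence $G_n$ is Mittag-Leffler.

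The exterior $M_n$ of $K_n$ is irreducible with incompressible boundary, since every other component links $A$. We use the standard theory of its JSJ decomposition \cite{js,jo,wa}. Each piece is hyperbolic or Seifert fibered. The sphere $S$ contains no Klein bottle and no nonseparating torus, and $M_n\ne T^2\times[0,1]$. So each Seifert piece has a planar base and a fibration that is unique up to isotopy. A \emph{twist} along a torus $T\subset M_n$ is a diffeomorphism, supported in a collar $T\times[0,1]$, that is given by a loop of translations of $T$. Let $H_n\subset G_n$ be the subgroup generated by all twists.

\medskip
\noindent{\bf Step 2: $H_n$ has finite index in $G_n$.}
This is a case of Johannson's theorem \cite{jo}, and we recall the reason. Represent elements of $G_n$ by maps that are the identity near $K_n$ and preserve the JSJ system. A hyperbolic piece has a finite mapping class group. The homology of a torus in $S$ has a basis, canonical up to signs, given by the classes that die on its two sides. So a subgroup of finite index preserves each piece, each JSJ torus and each exceptional fiber, acts trivially on the homology of these tori, and acts trivially up to isotopy on the hyperbolic pieces.

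On a Seifert piece, an element of this subgroup can be made fiber-preserving. It then induces a pure mapping class of the planar base, which is a product of Dehn twists. These lift to twists along vertical tori. After undoing them, we are left with a map that rotates the fibers according to a function from the base to $S^1$. Its degree on each boundary circle is zero, because the map acts trivially on the homology of the boundary tori. The base is planar, so the function is null-homotopic. Our element is now isotopic to the identity on every piece, and is therefore a product of twists along the JSJ and boundary tori.

\medskip
\noindent{\bf Step 3: The images of $H_N$ in $G_n$ stabilize.}
A compressible torus in $M_n$ bounds a solid torus or lies in a ball. In both cases its twists are trivial in $G_n$: rotate the solid torus, or apply Cerf's theorem \cite{ce}. So the image of $H_N$ is generated by the twists along $\cT_N$, the set of isotopy classes of incompressible tori in $M_n$ that have a representative in $M_N$. These sets decrease with $N$, and we must show that they stabilize.

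Let $E\subset M_N$ be the disjoint union of the Seifert pieces of $M_N$ and of collars of its JSJ and boundary tori. Every member of $\cT_N$ is represented by a vertical torus in $E$. Discard the components of $E$ that contain no such torus. In those that remain, the regular fiber is nontrivial in $\pi_1(M_n)$. So a boundary torus of $E$ that compresses in $M_n$ does not lie in a ball, and must bound a solid torus in which the fiber is not a meridian. This solid torus contains no incompressible torus, and hence no component of $E$. Adding all these solid tori, and extending the fibration over them, we get a Seifert submanifold $\bar E\subset M_n$ with incompressible boundary. Vertical tori of $\bar E$ can be pushed off the added solid tori. Hence $\cT_N$ consists exactly of the incompressible vertical tori of $\bar E$.

Now $\bar E$ is isotopic to a fibered submanifold of the characteristic submanifold of $M_n$. Let $P$ be the union of the bases of the Seifert pieces of $M_n$, with the cone points removed. Apart from the finitely many JSJ and boundary tori, $\cT_N$ thus corresponds to the set of essential curves lying in some essential subsurface $P_N\subset P$. A component of $P_N$ that is not an annulus or a pair of pants is filled by its curves. So the unions of such components are nested up to isotopy, and they stabilize because $P$ has finite type. From then on the remaining curves form a decreasing sequence of finite sets. Hence $\cT_N$ stabilizes.

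\medskip
For large $N$, the images of $G_N$ in $G_n$ form a decreasing sequence of groups that contain one fixed subgroup with finite index, by Steps 2 and 3. Such a sequence stabilizes.
\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{unknot} and \ref{links}}\label{proofs}

\subsection{Proof of Theorem \ref{unknot}}
Put $\eps_n=2^{-n}$. Using the bijection of Proposition \ref{mark}, choose finite sets $L_1\subset L_2\subset\cdots$ of ribs of $X$ such that
\[
L_n\supset L_{\eps_n}(X)\qquad\text{and}\qquad L_n'\supset L_{\eps_n}(Y).
\]
We ask that $L_1$ contain the first rib and at least two others. The first ribs of $X$ and $Y$ correspond, since both have period $c_1$. The sets $\cC_n=\cC(L_n,L_n')$ are nonempty by Proposition \ref{mark}. By Lemma \ref{braiding} and Propositions \ref{pencil} and \ref{ML}, they form a Mittag-Leffler sequence, and every class in $\cC(L_n,L_n')$ or $\cC(L_n',L_n)$ is invertible.

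Fix a large $m$. Choose $N\ge m$ so that the image of $\cC_N$ in $\cC_m$ is the stable one, and choose $r<1$ larger than $s$, $r_{L_N}$ and $e^{-\eps_m}$. Let $\phi\colon rX\to\Int Y$ be a symplectic embedding. Then $W_\phi^{\eps_m}$ has a marking from $L_N$ to $L_N'$. Deleting components gives a class $\zeta_m$ in the stable image, and we extend it to a compatible sequence $\zeta_n\in\cC_n$, $n\ge m$.

Each $\zeta_n$ is represented by a cobordism from a dilate of $X$ to a dilate of $Y$ of length less than $4\eps_n$. For $n=m$ we take $W_\phi^{\eps_m}$. For $n>m$, Proposition \ref{mark} gives some marked cobordism $W$ from $L_n$ to $L_n'$ of length less than $\eps_n$. Below it we stack a representative of $[W]^{-1}\circ\zeta_n$ of length less than $3\eps_n$, from Proposition \ref{inflate}(1). In the same way, $\zeta_n^{-1}$ is represented by a cobordism from a dilate of $Y$ to a dilate of $X$ of length less than $4\eps_n$. Pad these two representatives by $2\eps_n$ at both ends, and call the results $P_n$ and $Q_n$.

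In particular, $P_m=W_\phi^{3\eps_m}$ starts at $aX$ with $a=re^{-3\eps_m}$. Rescale the later cobordisms so that they fit together, and form the open symplectic manifold
\[
M=aX\cup P_m\cup Q_m\cup P_{m+1}\cup Q_{m+1}\cup\cdots .
\]
The lengths are positive, since $X$ and $Y$ have the same volume. Their sum $\ell$ is at most $32\eps_m$. Put $b=ae^\ell$, so that $b>1$.

The marked cobordism $P_n\cup Q_n$ represents the identity of $\cC(L_n,L_n)$, and is padded by at least $\eps_n$ at both ends. By Proposition \ref{inflate}(2) it is trivial. Grouping the pieces as
\[
M=aX\cup(P_m\cup Q_m)\cup(P_{m+1}\cup Q_{m+1})\cup\cdots
\]
gives a symplectomorphism $M\to\Int bX$ which is the identity on $aX$.

Since $\zeta_{n+1}$ restricts to $\zeta_n$, the cobordism $Q_n\cup P_{n+1}$ has a marking that represents the identity of $\cC(L_n',L_n')$. It too is padded by at least $\eps_n$ at both ends, so it is trivial. Moreover $aX\cup P_m$ is $e^{3\eps_m}Y$, with $aX$ included by $\phi$. The grouping
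\[
M=(aX\cup P_m)\cup(Q_m\cup P_{m+1})\cup(Q_{m+1}\cup P_{m+2})\cup\cdots
\]
therefore gives a symplectomorphism $M\to\Int bY$ which equals $\phi$ on $aX$.

Together these yield a symplectomorphism $\Phi\colon\Int bX\to\Int bY$ extending $\phi|_{aX}$. Then $\Phi'(x)=b^{-1/2}\Phi(b^{1/2}x)$ is a symplectomorphism $\Int X\to\Int Y$. If $m$ was chosen so that $se^{32\eps_m}<1$, then $bs<a$, and
\[
x\mapsto t^{-1/2}\phi(t^{1/2}x),\qquad1\le t\le b,
\]
is a path of symplectic embeddings $sX\to\Int Y$ from $\phi$ to $\Phi'$. It extends to a compactly supported Hamiltonian isotopy of $\Int Y$. Correcting $\Phi'$ by this isotopy gives a symplectomorphism that agrees with $\phi$ on $sX$. \qed

\subsection{Proof of Theorem \ref{main}}
The first assertion is Proposition \ref{residual}. The implications (d)$\Rightarrow$(c)$\Rightarrow$(b)$\Rightarrow$(a) follow from the definitions, and (c)$\Rightarrow$(d) follows from Theorem \ref{unknot}.

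Assume (a) and let $r<1$. Choose $j$ with $r^{1/2}X\subset X_j\subset\Int X$. Then $e_j(Y)=e_j(X)\ge1$, so $r^{1/2}X_j$ embeds in $\Int Y$, and hence so does $rX$. The same argument with $X$ and $Y$ exchanged gives (c). \qed

\subsection{Proof of Theorem \ref{links}}
By Theorem \ref{main}, condition (c) holds, and Proposition \ref{mark} provides the bijection. Let $L$ be a finite set of ribs, which we may assume contains the first one. The set $\cC(L,L')$ is nonempty. By Lemma \ref{braiding} and Proposition \ref{pencil}, $L$ is carried to $L'$ by a sequence of contactomorphisms and transverse isotopies that respect the labels. Transverse isotopies extend to contact isotopies, and the theorem follows. \qed

\section{Further Questions}\label{open}

\subsection{Beyond generic convex domains}
Dynamical convexity enters only through Lemma \ref{braiding}. The results of Sections \ref{thin} and \ref{inflation} hold on all of $\cG$. So Theorem \ref{main} would extend to all generic star-shaped domains if the following had a positive answer.

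\begin{question}
Let $L$ and $L'$ be corresponding finite sets of ribs of two domains in $\cG$ with the same capacities. Once $L$ is large enough, is every class in $\cC(L,L')$ invertible, and do these sets form a Mittag-Leffler sequence as $L$ grows?
\end{question}

The two groupings of the telescope use (G3) for $X$ and for $Y$, respectively. Our argument says nothing when only one of the domains is generic.

\begin{question}
Do any two convex domains in $\RR^4$ with the same capacities have symplectomorphic interiors?
\end{question}

\subsection{Fewer capacities}
The capacities $e_j$ are hard to compute. Complex conjugation preserves the ECH capacities, so the following is the most one can ask of them.

\begin{question}
If two generic convex domains in $\RR^4$ have the same ECH capacities, are their interiors related by a symplectic or anti-symplectic diffeomorphism?
\end{question}

\end{document}
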